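\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Lat}{\mathbb{L}}
\newcommand{\cc}{\leftrightarrow}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\mass}{\mathsf{m}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\maj}{\mathsf{c}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}

\title{Entanglement entropy of the near-critical Ising chain\\ in a magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
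\maketitle

\begin{abstract}
\noindent
We consider the ground state of the quantum Ising chain with transverse field $g$ and longitudinal field $h$, close to the critical point $(g,h)=(1,0)$. Let $\xi=\min\{|g-1|^{-1},h^{-8/15}\}$. We prove that, up to uniformly bounded errors, a block of $n$ spins has entropy $\frac16\log\min\{n,\xi\}$ and half of the chain has entropy $\frac1{12}\log\xi$. This is the off-critical formula of Calabrese and Cardy \cite{CC04}, for a chain which is not integrable when $h>0$. Above the scale $\xi$ the proof uses corner transfer matrices together with a gap estimate obtained from the random current backbone. Below that scale it uses only the energy density of the state.
\end{abstract}

\section{Introduction}
The Ising chain in a transverse field \cite{Pfe70} is the standard example of a quantum phase transition, and it has guided much of the work on entanglement in extended systems. At a critical point with central charge $\mathfrak c$, the entropy of $n$ consecutive spins is expected to grow like $\frac{\mathfrak c}3\log n$ \cite{HLW94,VLRK03}. Calabrese and Cardy \cite{CC04} predicted what happens under a perturbation that produces a large but finite correlation length $\xi$. Whatever the perturbation, the growth should stop at $\frac{\mathfrak c}3\log\xi$, and a half-line should have entropy $\frac{\mathfrak c}6\log\xi$. The prediction has been confirmed through exact solutions, for free fermions \cite{IJK05,IMM08} and for chains whose corner transfer matrix can be diagonalised \cite{CC04,EER10}. We know of no proof for a perturbation that destroys integrability.

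The basic such perturbation is a longitudinal field. Let $X_j,Y_j,Z_j$ be the Pauli matrices at the site $j$. For $g>0$ and $h\ge0$ define
\begin{align*}
H_N=-\sum_{j=-N-1}^{N}Z_jZ_{j+1}-\sum_{j=-N}^N\left(gX_j+hZ_j\right),\qquad Z_{\pm(N+1)}=1.
\end{align*}
The point $(g,h)=(1,0)$ is critical with $\mathfrak c=\frac12$, and for $h>0$ the chain has no non-trivial local conserved quantities \cite{Chi24}. Let $\psi_N$ be the unique ground state, $\Delta_N$ the spectral gap, and $S_N(A)$ the von Neumann entropy of the spins in $A$ in the state $\psi_N$. As $N\to\infty$ the ground states converge to a translation invariant state $\Omega_{g,h}$.\footnote{This is standard. Imaginary time correlations of the $Z_j$ are monotone in the volume by Griffiths' inequality. Their time derivatives of each order are bounded uniformly in $N$ and therefore converge too, and the operators $Z_j$ and $[H_N,Z_j]$ generate all local observables.} Put
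\begin{align*}
S(n)=\lim_{N\to\infty}S_N([1,n]),\qquad \xi=\min\left\{|g-1|^{-1},\,h^{-\frac8{15}}\right\}.
\end{align*}

\begin{theorem}\label{main}
There are $\xi_0,C\in(0,\infty)$ such that for all $g>0$ and $h\ge0$ with $\xi_0\le\xi<\infty$ and all $n\ge1$,
\begin{align*}
\left|S(n)-\tfrac16\log\min\{n,\xi\}\right|\le C.
\end{align*}
Further, for all $N$ large enough depending on $g$ and $h$,
\begin{align*}
\left|S_N([1,N])-\tfrac1{12}\log\xi\right|\le C\qquad\text{and}\qquad C^{-1}\le\xi\Delta_N\le C.
\end{align*}
In particular, for $g=1$ the entropy of the half-chain is $\frac2{45}\log\frac1h+O(1)$ as $h\to0$.
\end{theorem}

\noindent We derive Theorem \ref{main} from two results. The first controls the scales above $\xi$. Throughout, $r=\lfloor\xi\rfloor$.

\begin{theorem}\label{large}
There are $\xi_0,C\in(0,\infty)$ such that the following holds when $\xi_0\le\xi<\infty$. Let $j\in\Z$, $N\ge|j|+30r$, $L=[-N,j)$ and $R=(j+r,N]$. Then
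\begin{align*}
S_N(L)+S_N(R)-S_N(L\cup R)\le C.
\end{align*}
Moreover $C^{-1}\le\xi\Delta_N\le C$ and $\Omega_{g,h}(Z_0)\le C\xi^{-\frac18}$.
\end{theorem}

\noindent The second controls the scales below $\xi$ and is not specific to ground states. Recall that the ground state energy per site at $h=0$ is $-e(g)$, where $e(g)=\frac1\pi\int_0^\pi\sqrt{1+g^2-2g\cos k}\,dk$ \cite{Pfe70}.

\begin{proposition}\label{small}
There is a $C<\infty$ with the following property. Let $g>0$, let $\Omega$ be any translation invariant state of the spin chain, and put $\varepsilon=e(g)-\Omega(gX_0+Z_0Z_1)$. Then the entropy $S_\Omega(n)$ of $n\geq 1$ consecutive spins satisfies
\begin{align*}
\left|S_\Omega(n)-\tfrac16\log n\right|\le C\left(1+n^2\varepsilon+n^2(g-1)^2\right).
\end{align*}
\end{proposition}

\noindent To prove Theorem \ref{large} we write $\psi_N$ as a partition function of a planar Ising model and pin the spins in two notches, one above and one below the interval between $L$ and $R$. The gap shows that distant notches hardly change the state, and corner transfer matrices compare the pinned state to a product state. For Proposition \ref{small} we show that a state of low energy has nearly the entropy of the quasi-free state with the same covariance.

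Let us first see that the two results fit together.

\begin{proof}[Proof of Theorem \ref{main}]
A translation invariant ground state minimises the energy per site \cite[Section 6.2.7]{BR}. Comparing $\Omega_{g,h}$ with a spin-flip invariant ground state of the chain at $h=0$ gives $\varepsilon\le h\,\Omega_{g,h}(Z_0)\le C\xi^{-2}$. Hence Proposition \ref{small} gives the claim about $S(n)$ for $n\le m$, where $m=r+1$.

By strong subadditivity $S(n)$ is concave. Being non-negative, it is therefore non-decreasing. Let $s(j)=S_N([-N,j))$. Since $\psi_N$ is pure, subadditivity and Theorem \ref{large} give, for fixed $j,n$ and $N\to\infty$,
\begin{align}\label{two}
s(j)+s(j+n)\ge S(n)-o(1),\qquad s(j)+s(j+m)\le S(m)+C+o(1).
\end{align}
Add the second inequality at $j-m$ and at $j$, and subtract $s(j-m)+s(j+m)\ge S(2m)-o(1)\ge S(m)-o(1)$. This gives $s(j)\le\frac12S(m)+C+o(1)$ for every $j$. Inserting this bound in the first inequality of \eqref{two} yields $S(n)\le S(m)+2C$ for all $n$, as well as $s(1)\ge\frac12S(m)-C-o(1)$. Since $S_N([1,N])=s(1)$, the theorem follows.
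\end{proof}

For $h>0$ the earlier evidence came from field theory and numerics, see for example \cite{CCD08,Pal16}. On the rigorous side, the area law of \cite{Has07}, as sharpened in \cite{AKLV13}, bounds the entropy by the inverse gap up to logarithms. Here that is a power of $1/h$. Graphical representations were used in \cite{GOS08} to bound the entropy in a strong transverse field. Our method does not identify the additive constant, and it does not cover the R\'enyi entropies.

The gap estimate is the quantum counterpart of the mass scaling of the isotropic planar model, which was proven in \cite{CJN20} and again in \cite{KR22,JK25} (see \cite{Pan26} for dimensions $d\ge4$). We need it uniformly in the anisotropy and in $g$, so we include a proof.

\section{Preliminaries}
We first collect what we need about the classical model. The Ising model on a finite graph $G$ with couplings $J_e\ge0$ and field $b$ gives the configuration $\sigma$ the weight $\exp(\sum_{xy}J_{xy}\sigma_x\sigma_y+\sum_xb_x\sigma_x)$. We write $\langle\cdot\rangle_{G,b}$ for the expectation and $\langle\sigma_x;\sigma_y\rangle_{G,b}$ for the covariance. A pinned spin can be viewed as a field on its neighbours, so boundary conditions are included. The FKG inequality holds for every $b$. For $b\ge0$ we also have Griffiths' inequalities and the inequality of \cite{GHS70}:
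\begin{align}\tag{GHS}
\langle\sigma_x;\sigma_y\rangle_{G,b}\text{ does not increase when $b$ increases or when spins are pinned to $+$.}
\end{align}

Let $\Lat=\Z\times\delta\Z$ with $1/\delta\in\N$, and define $J^*$ by $e^{-2J^*}=\tanh J$. Horizontal edges of $\Lat$ have coupling $\delta$ and vertical edges have coupling $(g\delta)^*$. Lengths refer to the sup-norm of $\R^2$, and $\Lambda_n(x)=x+[-n,n]^2$. The constants $c,C,n_0\in(0,\infty)$ may change from line to line. They do not depend on $g,h,N$ or $\delta$, as long as $\xi\ge\xi_0$ and $\delta$ is small enough depending on $g$ and $h$. We assume both from now on.

\subsubsection*{The transfer matrix}
Let $\mu_{N,T}$ be the Ising measure on $[-N,N]\times(-T,T)$ with field $h\delta$ and plus boundary conditions, and let $\mu_N$ be its limit as $T\to\infty$. The row-to-row transfer matrix is a multiple of
\begin{align*}
\mathsf V=e^{\delta D/2}\,e^{g\delta\sum_jX_j}\,e^{\delta D/2},\qquad D=\sum_jZ_jZ_{j+1}+h\sum_jZ_j.
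\end{align*}
It is positive definite and has positive entries. Write the ratio of its two largest eigenvalues as $e^{\delta\Delta_{N,\delta}}>1$. As $\delta\to0$ we have $(\mathsf V-1)/\delta\to-H_N$, so the Perron vector of $\mathsf V$ tends to $\psi_N$ and $\Delta_{N,\delta}\to\Delta_N$. Under $\mu_N$ the rows form a reversible Markov chain. So if $F$ depends on the spins at heights at most $s$, and $F'$ on those at heights at least $s+t$, then
\begin{align}\tag{GAP}
|\Cov(F,F')|\le e^{-\Delta_{N,\delta}t}\sqrt{\Var F\,\Var F'}.
\end{align}
The following converse goes back to \cite{Leb72}. Its proof applies to any of the strips that we consider.

\begin{lemma}\label{converse}
If $\langle\sigma_{(j,0)};\sigma_{(j,t)}\rangle\le e^{-\kappa t+o(t)}$ under $\mu_N$ for every $j$, then $\Delta_{N,\delta}\ge\kappa$.
\end{lemma}
\begin{proof}
Let $F_t$ be the second eigenfunction of the Markov chain evaluated on the row at height $t$, and let $\Sigma_t$ be the sum of the spins in that row. For a large $a$ both $a\Sigma_t+F_t$ and $a\Sigma_t-F_t$ are increasing, so FKG gives $\Cov(F_0,F_t)\le a^2\Cov(\Sigma_0,\Sigma_t)$. Since $\mathsf V$ is positive definite, the Cauchy--Schwarz inequality bounds the last covariance by $(2N+1)\sum_j\langle\sigma_{(j,0)};\sigma_{(j,t)}\rangle$.
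\end{proof}

We use three consequences of the exact solution at zero field. In the plus state on $\Lat$,
\begin{align}
\langle\sigma_{(0,0)};\sigma_{(0,t)}\rangle^+_\Lat&\le e^{-2|g-1|t+o(t)}&&\text{as }t\to\infty,\label{exact1}\\
cn^{-\frac14}\le\langle\sigma_{(0,0)}\sigma_{(n,0)}\rangle^+_\Lat&\le Cn^{-\frac14}&&\text{for }n_0\le n\le5r.\label{exact2}
\end{align}
The first follows from the known correlation length on either side of the critical point \cite{MW73}. For the second, the row correlation is an $n\times n$ Toeplitz determinant whose symbol has the parameters $\alpha_1=\tanh\delta\tanh g\delta$ and $\alpha_2=\tanh g\delta/\tanh\delta$ \cite[Chapter VIII]{MW73}. As $\delta\to0$ they tend to $0$ and $g$, and the determinant becomes the diagonal correlation $D_n(g)$ of the isotropic model with $\sinh^22\beta=1/g$. For each real $s$, the sequence $n^{1/4}D_n(1+s/n)$ has a finite positive limit (\cite{WMTB76}, \cite[Theorem 1.1]{CIM23}). Since $D_n$ is monotone in $g$ and $|g-1|\le5/n$, we get \eqref{exact2}.

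Finally, let $K,J>0$ and $w\ge n_0$. The two largest eigenvalues of $\exp(K\sum_{j=1}^wX_j)\exp(J\sum_{j=1}^{w-1}Z_jZ_{j+1})$, the transfer matrix of a free strip, have a ratio $e^\alpha$ with
\begin{align}\label{exact3}
\cosh\alpha\le\cosh(2K-2J)+Cw^{-2}\sinh2K\sinh2J.
\end{align}
Indeed, in the solution of the strip \cite{Kau49,Abr71}, $\cosh\alpha$ is the lowest eigenvalue of a Hermitian one-particle matrix. This matrix has a principal submatrix of size $w-O(1)$ which is Toeplitz with symbol $\cosh2K\cosh2J-\sinh2K\sinh2J\cos k$, and \eqref{exact3} follows from the variational principle.

\subsubsection*{The random cluster model}
For $b\ge0$ and a set of vertices $\cC$ let $b(\cC)=\sum_{x\in\cC}b_x$. The random cluster measure on sets $\omega$ of open edges is
\begin{align*}
\phi_{G,b}(\omega)\propto\prod_{e\in\omega}(e^{2J_e}-1)\prod_{\cC\text{ cluster of }\omega}2\cosh b(\cC).
\end{align*}
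Giving the clusters independent spins with means $\tanh b(\cC)$ produces the Ising model. The measure is a marginal of the usual random cluster measure on $G$ with a ghost vertex added. Hence it satisfies the FKG inequality, and in a region where $b=0$ its conditional law given the outside is a mixture of zero field measures with boundary conditions. These lie between the free measure $\phi^0$ and the wired measure $\phi^1$. See \cite{Gri06}.

For disjoint sets of vertices $A,A'$ let $p_G(A,A')=\cZ^{+-}/\cZ^{++}$, where $\cZ^{\pm\pm}$ are the zero field partition functions with $A$ and $A'$ pinned to the indicated signs. It is the probability that no open path joins $A$ to $A'$ when $A\cup A'$ is wired, so it increases when edges are deleted. Ding, Song and Sun \cite{DSS23} proved that, for a field $b$ with arbitrary signs,
\begin{align}\tag{DSS}
\langle\sigma_x;\sigma_y\rangle_{G,b}\le\langle\sigma_x\sigma_y\rangle_{G,0}.
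\end{align}

\begin{lemma}\label{ratio}
Let $b$ be any real field, let $\mu(u,v)$ be the joint law of the spins in $A$ and in $A'$, and let $p=p_G(A,A')$. Then
\begin{align*}
1\le\frac{\mu(u,v)\mu(-,-)}{\mu(u,-)\mu(-,v)}\le p^{-2}\qquad\text{and}\qquad p^4\le\frac{\mu(u,v)}{\mu(u)\mu(v)}\le p^{-4}.
\end{align*}
\end{lemma}
\begin{proof}
The FKG lattice condition passes to marginals \cite{KR80}. So the first ratio increases in $u$ and in $v$, and it suffices to bound it at $(+,+)$. Contract $A$ and $A'$ to two vertices $x,y$. Their joint law is proportional to $\exp(K\sigma_x\sigma_y+a\sigma_x+a'\sigma_y)$ for some $K,a,a'$, and the ratio at $(+,+)$ is $e^{4K}$. After adding the fields $-a$ and $-a'$ at $x$ and $y$, (DSS) reads $\tanh K\le(1-p)/(1+p)$, that is, $e^{2K}\le1/p$. It follows that $\mu(u,v')\mu(u',v)$ and $\mu(u,v)\mu(u',v')$ always agree up to a factor $p^{\pm4}$. Summing over $u',v'$ gives the second claim.
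\end{proof}

Crossing estimates are known for the isotropic model at and near criticality \cite{DHN11,DGP14} and for the critical quantum model \cite{DLM18}. Lemma \ref{ratio} gives the near-critical anisotropic version quickly.

\begin{lemma}\label{rsw}
Let $n_0\le n\le r$ and consider the model at zero field.
\begin{enumerate}
\item[(a)] If two opposite sides $A,A'$ of a rectangle $Q$ have length $\ell\ge n$ and distance $n$, then $p_Q(A,A')\ge e^{-C\ell/n}$.
\item[(b)] Let $U$ be a rectangle with sides at most $\kappa n$, and consider the frame of width $n$ around $U$ with any boundary condition. It contains an open circuit around $U$ with probability at least $c(\kappa)>0$, and the same holds for a dual circuit.
\end{enumerate}
\end{lemma}
\begin{proof}
The dual model has horizontal coupling $g\delta$ and vertical coupling $\delta^*$. All steps below apply to it as well.

(a) By Kramers--Wannier duality, $p=p_Q(A,A')$ is the correlation between the two ends of a piece of a free dual strip, when each end is contracted to a vertex. Let this piece be $q$ lattice steps long. Contracting every $q$-th cross-section of the infinite dual strip increases its correlations, so they decay at least by a factor $p$ every $q$ steps. Lemma \ref{converse} gives $p\ge e^{-\alpha q}$ with $\alpha$ as in \eqref{exact3}. For a vertical strip we have $\{K,J\}=\{\delta,g\delta\}$, $w=n$ and $q=\ell/\delta+1$. Since $|g-1|\le1/n$, we get $\alpha\le C\delta/n$. For a horizontal strip we have $\{K,J\}=\{\delta^*,(g\delta)^*\}$, $w=n/\delta$ and $q=\ell+1$. Then $|K-J|\le C|g-1|$ and $\sinh2K\sinh2J\le C\delta^{-2}$, so $\alpha\le C/n$.

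(b) Let $Q'$ be an $n\times\kappa n$ rectangle and let $Q$ be $Q'$ prolonged by an $n\times n$ square at each end. Wire the long sides of $Q$ together. By (a), with probability at least $c(\kappa)$ no open path in $Q'$ joins them, that is, $Q'$ has a lengthwise dual crossing. Wiring also the short sides amounts to conditioning their spins to be $+$. We apply Lemma \ref{ratio} to the unpinned spins of $Q'$ and of the short sides. The relevant $p$ is a product of two factors, one for each square, and both are at least $c$ by (a). Hence the conditioning changes the law of the spins in $Q'$, and thus of the edges in $Q'$, by a bounded factor. So the dual crossing has probability at least $c(\kappa)$ under $\phi^1_Q$, and therefore under any boundary condition. By duality the same is true for open crossings. Four such rectangles of width about $n/3$ and FKG give the circuits.
\end{proof}

\begin{lemma}\label{arm}
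Let $n_0\le n\le r$. Then $\phi^1_{\Lambda_{2n}(0)}(0\cc\partial\Lambda_n(0))\le Cn^{-\frac18}$. If a rectangle $U$ with sides at most $100n$ contains $\Lambda_{2n}(z)$ and $\Lambda_{2n}(z')$, then $\phi^0_U(z\cc z')\ge cn^{-\frac14}$.
\end{lemma}
\begin{proof}
We argue as in \cite{DHN11}. Let $\pi_n=\phi^0_{\Lambda_{2n}(0)}(0\cc\partial\Lambda_n(0))$. Given the arm, a dual circuit surrounds $\Lambda_n(0)$ in $\Lambda_{2n}(0)$ with probability at least $c$, and the measure inside the outermost such circuit is free. So the wired probability is at most $C\pi_n$. Arms from $z$ and $z'$ can be joined by boundedly many open circuits, so FKG and Lemma \ref{rsw} give $\phi_U^0(z\cc z')\ge c\pi_n^2$. Thus $c\pi_n^2\le\langle\sigma_{(0,0)}\sigma_{(5n,0)}\rangle_\Lat^+\le C\pi_n^2$, and \eqref{exact2} concludes.
\end{proof}

For a finite $A\subset\Lat$ define the rescaled volume and magnetisation
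\begin{align*}
\mass(A)=\delta r^{-\frac{15}8}|A|,\qquad\Phi_A=\delta r^{-\frac{15}8}\sum_{z\in A}\sigma_z.
\end{align*}
We say that a field has \emph{strength} $\theta$ on $A$ if it equals $\theta\delta r^{-15/8}$ there. The field $h\delta$ has strength $hr^{15/8}\le1$. The next lemma uses (GHS) in the manner of \cite{CGN14}.

\begin{lemma}\label{moment}
Let $G$ be a rectangle containing $B=\Lambda_{20r}(x)$. Let $b\ge0$ have strength $\theta\in[0,1]$ on $B$, and let $b^\circ$ be $b$ set to zero on $B$. Then $\langle e^{2\Phi_B}\rangle_{G,b^\circ}\le C$, and under $\langle\cdot\rangle_{G,b}$ the mean and variance of $\Phi_B$ are at most $C$.
\end{lemma}
\begin{proof}
Let $\langle\cdot\rangle_B^+$ be the zero field measure on $B$ with plus boundary conditions. By Lemma \ref{arm} and (GHS),
\begin{align*}
\langle\sigma_z\rangle_B^+\le C(1+\operatorname{dist}(z,B^c))^{-\frac18},\qquad\langle\sigma_z;\sigma_{z'}\rangle_B^+\le\langle\sigma_z\sigma_{z'}\rangle^+_\Lat\le C(1+|z-z'|)^{-\frac14}.
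\end{align*}
Summing shows that $\Phi_B$ has bounded mean and variance under this measure. By FKG and then (GHS),
\begin{align*}
\log\langle e^{2\Phi_B}\rangle_{G,b^\circ}\le\log\langle e^{2\Phi_B}\rangle_B^+\le2\langle\Phi_B\rangle_B^++2\langle\Phi_B;\Phi_B\rangle_B^+\le C.
\end{align*}
The function $F(s)=\log\langle e^{s\Phi_B}\rangle_{G,b^\circ}$ is convex and increasing on $[0,2]$ with $F(0)=0$, so $F'(\theta)\le F(2)\le C$. By (GHS), and since all moments of $\Phi_B$ are non-negative, $F''(\theta)\le F''(0)\le\langle\Phi_B^2\rangle_{G,b^\circ}\le e^{F(2)}\le C$.
\end{proof}

\subsubsection*{Backbone exploration}
Let $G$ be a rectangle and $b\ge0$. Join each vertex $z$ to a ghost $\mathfrak g$ by an edge with coupling $b_z$. A current $\nn$ assigns a non-negative integer to each edge and has weight $w(\nn)=\prod_eJ_e^{\nn_e}/\nn_e!$. Its set of sources $\partial\nn$ consists of the vertices of $G$ with odd total current. The sum $\cZ_{G,b}=\sum_{\partial\nn=\emptyset}w(\nn)$ is the Ising partition function divided by the number of spin configurations. The switching lemma \cite{GHS70,Aiz82} gives
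\begin{align*}
\langle\sigma_x;\sigma_y\rangle_{G,b}=\sum_{\substack{\partial\nn=\{x,y\}\\\partial\nn'=\emptyset}}\frac{w(\nn)w(\nn')}{\cZ_{G,b}^2}1[x\not\cc\mathfrak g\text{ in }\nn+\nn']\le\sum_{\partial\nn=\{x,y\}}\frac{w(\nn)}{\cZ_{G,b}}1[x\not\cc\mathfrak g\text{ in }\nn].
\end{align*}
For a current in the last sum we walk from $x$ as follows. At the current vertex, inspect the edges of $G$ that have not yet been inspected in the order right, left, straight (use a fixed order in the first step), and follow the first one with odd current. By parity such an edge exists until the walk reaches $y$, where it stops. The walk $\gamma$ is the \emph{backbone}. It determines the set $\bar\gamma$ of inspected edges. The order of inspection is that of Klausen and Raoufi \cite{KR22}, who observed that it makes $\bar\gamma$ a barrier for other paths.

\begin{claim}\label{barrier}
A self-avoiding path that uses no edge of $\bar\gamma$ does not cross $\gamma$.
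\end{claim}
\begin{proof}
If $\gamma$ goes straight through a vertex, then all edges at that vertex are in $\bar\gamma$. So at a vertex through which both paths pass, $\gamma$ turns and the other path uses the two remaining edges. Rounding off both corners at each such vertex separates the paths.
\end{proof}

The next bound is a form of the backbone estimate of Aizenman and Fern\'andez \cite{AF86}. The graph $G\setminus\bar\gamma$ has the same vertices as $G$.

\begin{lemma}\label{backbone}
With the maximum taken over all backbones from $x$ to $y$,
\begin{align*}
\langle\sigma_x;\sigma_y\rangle_{G,b}\le\max_\gamma\frac{\cZ_{G\setminus\bar\gamma,b}\,\cZ_{G,0}}{\cZ_{G\setminus\bar\gamma,0}\,\cZ_{G,b}}.
\end{align*}
\end{lemma}
\begin{proof}
The walk is $\gamma$ exactly when $\nn$ is odd on $\gamma$ and even on $\bar\gamma\setminus\gamma$, and then the rest of $\nn$ has no sources. With $W(\gamma)=\prod_{e\in\gamma}\sinh J_e\prod_{e\in\bar\gamma\setminus\gamma}\cosh J_e$ we get $\langle\sigma_x;\sigma_y\rangle_{G,b}\le\sum_\gamma W(\gamma)\cZ_{G\setminus\bar\gamma,b}/\cZ_{G,b}$. For $b=0$ this sum equals $\langle\sigma_x\sigma_y\rangle_{G,0}\le1$.
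\end{proof}

\section{Main result}
In this section we prove Theorem \ref{large}, postponing the proof of the following gap estimate.

\begin{proposition}\label{gap}
If $N\ge30r$, then $c/r\le\Delta_{N,\delta}\le C/r$.
\end{proposition}

Fix $j,N,L,R$ as in Theorem \ref{large}, and let $T$ be a multiple of $r$. Whenever we cut the box of $\mu_{N,T}$ along a row or a column, the Boltzmann factors lying on the cut are shared equally between the adjacent pieces. Cut along the row at height $0$. The partition function of the lower half is a function of the spins in that row, and we let $\psi$ be this function normalised to a unit vector. It tends to $\psi_N$ when first $T\to\infty$ and then $\delta\to0$.

For $1\le n\le T/r$ define the \emph{notch}
\begin{align*}
O_n=[j-r,j+2r]\times[nr,T)
\end{align*}
and let $O_n'$ be its mirror image in the lower half. Define $\psi^{(n)}$ like $\psi$, but with the spins in $O_n'$ pinned to $+$. Then $\psi^{(T/r)}=\psi$, and we put $\psi^{(n)}=\psi$ for larger $n$. Let $\rho$ and $\rho_n$ be the reduced density matrices of $\psi$ and $\psi^{(n)}$ on $L\cup R$. It is enough to prove the next two lemmas for $n\le T/r$.

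\begin{lemma}\label{close}
For all $n\ge1$ it holds that $\|\rho-\rho_n\|_1\le Ce^{-cn}$.
\end{lemma}
\begin{proof}
For an Ising measure $\mu$ and disjoint finite sets $A,A'$ let
\begin{align*}
\cI_\mu(A,A')=\log\frac{\mu(\sigma\equiv+\text{ on }A\cup A')}{\mu(\sigma\equiv+\text{ on }A)\,\mu(\sigma\equiv+\text{ on }A')}=\int_0^\infty\!\!\int_0^\infty\sum_{x\in A,\,y\in A'}\langle\sigma_x;\sigma_y\rangle_{s,t}\,ds\,dt,
\end{align*}
where $\langle\cdot\rangle_{s,t}$ is $\mu$ with additional fields $s$ on $A$ and $t$ on $A'$. The second equality holds because the integrand is the mixed derivative of $\log\mu[\exp(s\sum_A(\sigma_x-1)+t\sum_{A'}(\sigma_y-1))]$. Gluing two halves of the box shows that
\begin{align*}
\langle\psi,\psi^{(n)}\rangle^2=\exp\left(-\cI_{\mu_{N,T}}(O_n,O_n')\right).
\end{align*}
Split $O_n$ into the cells $A_i=[j-r,j+2r]\times[ir,(i+1)r)$, and $O_n'$ into their mirror images $A_k'$. Let $x\in A_i$ and $y\in A_k'$. By (GHS), $\langle\sigma_x;\sigma_y\rangle_{s,t}$ only grows if we drop the additional fields outside $A_i\cup A_k'$ and replace $\mu_{N,T}$ by $\mu_N$. Hence
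\begin{align}\label{cells}
\cI_{\mu_{N,T}}(O_n,O_n')\le\sum_{i,k\ge n}\cI_{\mu_N}(A_i,A_k').
\end{align}
Let $F_i$ be the $\mu_N$-probability that $\sigma\equiv+$ on $A_i$ given the row at height $(i-1)r$, divided by the unconditional probability. Define $F_k'$ symmetrically. A dual circuit in the frame of width $\lfloor r/2\rfloor$ around $A_i$ separates $A_i$ from that row. So Lemmas \ref{ratio} and \ref{rsw}(b) give $0\le F_i\le C$, and likewise for $F'_k$. By the Markov property, (GAP) and Proposition \ref{gap},
\begin{align*}
\cI_{\mu_N}(A_i,A_k')=\log\left(1+\Cov(F_i,F_k')\right)\le Ce^{-c(i+k)}.
\end{align*}
Thus \eqref{cells} is at most $Ce^{-cn}$, and we conclude with $\|\rho-\rho_n\|_1\le2(1-\langle\psi,\psi^{(n)}\rangle^2)^{1/2}$.
\end{proof}

Next we compare $\rho_n$ to a product state. We use that the density matrix of a half-line is a product of four corner transfer matrices \cite{Bax82}. Fourth roots play a similar role in the modular nuclearity bounds of algebraic field theory \cite{BDL90,HS18}.

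\begin{lemma}\label{corner}
For all $n\ge1$ there is a product state $\tau_n=\tau_n^L\otimes\tau_n^R$ such that every orthogonal projection $P$ satisfies
\begin{align*}
(\Tr P\rho_n)^2\le e^{Cn}\Tr P\tau_n.
\end{align*}
\end{lemma}
\begin{proof}
Pin both notches, and cut the box along the row at height $0$ and along the columns $j$ and $j+r$. In each of these columns the unpinned spins are those at heights in $(-nr,nr)$. We write a configuration of them as $u=(s,u^+,u^-)$, where $s$ is the spin at height $0$ and $u^\pm$ are the parts above and below it.

Let $k(u,\tilde u)$ be the partition function of the whole region between the two columns, given their configurations. Let $\sA_s^L(\sigma_L,u^-)$ be the partition function of the lower left piece, given $s$, $u^-$ and the spins $\sigma_L$ on $L\times\{0\}$. We regard $\sA_s^L$ as a matrix, and define $\sA^R_s$ in the same way. By reflection symmetry, the partition function to the left of column $j$ is
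\begin{align*}
v_L(u)=\left((\sA_s^L)^\top\sA_s^L\right)(u^+,u^-),
\end{align*}
and similarly for $v_R$. The total partition function is $\cZ=\langle v_L,kv_R\rangle$. With $\sA_{s\tilde s}=\sA_s^L\otimes\sA_{\tilde s}^R$ we have
\begin{align*}
\cZ\Tr P\rho_n=\sum_{u,\tilde u}k(u,\tilde u)\left(\sA_{s\tilde s}^\top P\sA_{s\tilde s}\right)\left((u^+,\tilde u^+),(u^-,\tilde u^-)\right).
\end{align*}
For any real matrix $\sA$ the Hilbert--Schmidt norm obeys $\|\sA^\top P\sA\|_2^2=\Tr(P\sA\sA^\top)^2\le\Tr P(\sA\sA^\top)^2$. So the Cauchy--Schwarz inequality gives
\begin{align*}
(\cZ\Tr P\rho_n)^2\le\|k\|_2^2\,\Tr P(\Theta_L\otimes\Theta_R),\qquad\Theta_L=\sum_s\left(\sA_s^L(\sA_s^L)^\top\right)^2,
\end{align*}
with $\Theta_R$ defined likewise. Notice that $\Tr\Theta_L=\sum_s\|(\sA_s^L)^\top\sA_s^L\|_2^2=\|v_L\|^2$. Taking $\tau_n^L$ and $\tau_n^R$ to be $\Theta_L$ and $\Theta_R$ normalised, it remains to show that
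\begin{align}\label{remains}
\|k\|_2\,\|v_L\|\,\|v_R\|\le e^{Cn}\langle v_L,kv_R\rangle.
\end{align}
The kernel $k$ is symmetric, and it is proportional to the joint law of the two vertical sides in an Ising model on $[j,j+r]\times(-nr,nr)$. Put $f(u)=k(u,-)/\sqrt{k(-,-)}$. Lemmas \ref{ratio} and \ref{rsw}(a) give
\begin{align*}
f(u)f(\tilde u)\le k(u,\tilde u)\le Kf(u)f(\tilde u),\qquad K=e^{Cn}.
\end{align*}
The notches extend a distance $r$ beyond each of the two columns. Hence $v_L=kw_L$ and $v_R=kw_R$ for some positive vectors $w_L,w_R$. With $a_L=\langle f,w_L\rangle$ we get $a_Lf\le v_L\le Ka_Lf$, and similarly for $v_R$. So the left side of \eqref{remains} is at most $K^3a_La_R\|f\|^4$, while $\langle v_L,kv_R\rangle\ge a_La_R\|f\|^4$.
\end{proof}

The error in Lemma \ref{close} decays exponentially in $n$ and the constant in Lemma \ref{corner} grows at most exponentially. This is enough to bound a relative entropy, regardless of the two rates.

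\begin{proof}[Proof of Theorem \ref{large}]
Let $\tau=(\sum_{n\ge1}2^{-n}\tau_n^L)\otimes(\sum_{n\ge1}2^{-n}\tau_n^R)$, so that $\tau\ge4^{-n}\tau_n$. Since $\tau$ is a product state, the mutual information of $L$ and $R$ in $\rho$ is at most the relative entropy $D(\rho\|\tau)=\Tr\rho(\log\rho-\log\tau)$. Frenkel's formula \cite{Fre23}, in the form given in \cite{HT24}, states that
\begin{align}\label{frenkel}
D(\rho\|\tau)=\int_1^\infty\left(\frac{\Tr(\rho-t\tau)_+}t+\frac{\Tr(\tau-t\rho)_+}{t^2}\right)dt.
\end{align}
The second term contributes at most $1$. For the first, let $P$ project onto the positive part of $\rho-t\tau$, and put $x=\Tr P\tau_n$. By Lemmas \ref{close} and \ref{corner}, for every $n\ge1$,
\begin{align*}
\Tr(\rho-t\tau)_+\le Ce^{-cn}+\sqrt{e^{Cn}x}-t4^{-n}x\le Ce^{-cn}+\frac{4^ne^{Cn}}t.
\end{align*}
Choosing $n=1+\lfloor c'\log t\rfloor$ with a small $c'$ gives $\Tr(\rho-t\tau)_+\le Ct^{-c}$. Hence $D(\rho\|\tau)\le C$. Since $N$ is fixed, the bound on the mutual information survives the limits $T\to\infty$ and $\delta\to0$.

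The bounds on $\Delta_N$ follow from Proposition \ref{gap} as $\delta\to0$. Finally, Lemma \ref{moment} gives $\mu_N[\Phi_{\Lambda_{20r}(0)}]\le C$. Letting $\delta\to0$ we get $r^{-7/8}\sum_{|i|\le20r}\langle\psi_N,Z_i\psi_N\rangle\le C$, and letting $N\to\infty$ we get $\Omega_{g,h}(Z_0)\le Cr^{-1/8}$.
\end{proof}

\section{Proof of Proposition \ref{gap}}
Both bounds come from clusters that run along a tube and are large at both ends. Relative to a point $x$ define
\begin{align*}
U=[r,7r]\times[-13r,13r],\qquad U'=[2r,6r]\times[-12r,12r],\qquad B^\pm=[3r,5r]\times\pm[9r,11r].
\end{align*}
We also use the rotations of these sets about $x$ by multiples of $90^\circ$, for which the next lemma has the same proof. For $K\in(0,\infty]$ let
\begin{align*}
\Upsilon_K=\sum_{\cC\subset U,\ \mass(\cC)\le K}\mass(\cC\cap B^-)\,\mass(\cC\cap B^+),
\end{align*}
where the sum runs over open clusters.

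\begin{lemma}\label{tube}
There is a constant $K_0$ such that $\phi_{G,b}[\Upsilon_{K_0}]\ge c$ in the setting of Lemma \ref{moment}.
\end{lemma}
\begin{proof}
Write $\phi^\circ=\phi_{G,b^\circ}$. Let $z\in B^-$ and $z'\in B^+$. By Lemma \ref{arm} they are connected in $U'$ with $\phi^\circ$-probability at least $cr^{-1/4}$. Given this, $U\setminus U'$ contains a dual circuit with probability at least $c$, by Lemma \ref{rsw}. Summing over $z$ and $z'$,
\begin{align*}
\phi^\circ[\Upsilon_\infty]\ge c\,r^{-\frac{15}4}\,r^4\,r^{-\frac14}=c.
\end{align*}
The density of $\phi_{G,b}$ with respect to $\phi^\circ$ is $\Xi_\theta/\phi^\circ[\Xi_\theta]$, where
\begin{align*}
\Xi_\theta=\prod_\cC\frac{\cosh\left(b^\circ(\cC)+\theta\,\mass(\cC\cap B)\right)}{\cosh b^\circ(\cC)}.
\end{align*}
We have $1\le\Xi_\theta\le\Xi_1$, and $\phi^\circ[\Xi_1]=\langle e^{\Phi_B}\rangle_{G,b^\circ}\le C$ by Lemma \ref{moment}. So the density is at least $c$. Further, $\Xi_1\ge\prod_{\cC\subset U}\cosh\mass(\cC)\ge\frac1{24}\sum_{\cC\subset U}\mass(\cC)^4$, and therefore $\phi^\circ[\Upsilon_\infty-\Upsilon_K]\le CK^{-2}$. A large $K$ gives the claim.
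\end{proof}

\begin{proof}[Proof of Proposition \ref{gap}]
We start with the upper bound. Take $x=0$ and the random cluster measure $\phi$ associated with $\mu_{N,T}$. The conditional means of $\Phi_{B^\pm}$ given the edges are increasing functions. So by FKG and Lemma \ref{tube},
\begin{align*}
\Cov(\Phi_{B^-},\Phi_{B^+})\ge\phi\left[\sum_\cC\frac{\mass(\cC\cap B^-)\,\mass(\cC\cap B^+)}{\cosh^2b(\cC)}\right]\ge\frac{\phi[\Upsilon_{K_0}]}{\cosh^2K_0}\ge c.
\end{align*}
Both variances are at most $\Var\Phi_B\le C$. Letting $T\to\infty$, (GAP) gives $\Delta_{N,\delta}\le C/r$.

For the lower bound we use Lemma \ref{converse} with $x=(j,0)$ and $y=(j,t)$. If $\xi=|g-1|^{-1}$, its hypothesis holds with $\kappa=2/\xi$ by (GHS) and \eqref{exact1}. So assume that $\xi=h^{-8/15}$. Then the field $h\delta$ has strength at least $\frac12$. Let $b_\theta$ be the constant field of strength $\theta$. By (GHS) it suffices to prove that
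\begin{align}\label{decay}
\langle\sigma_x;\sigma_y\rangle_{G,b_{1/2}}\le Ce^{-ct/r}
\end{align}
for every rectangle $G\supset\Lambda_t(x)$ with free boundary conditions.

Fix a backbone $\gamma$ from $x$ to $y$, and let $\mathcal R(\theta)$ be the ratio in Lemma \ref{backbone} for the field $b_\theta$. Let $\cC_z$ be the cluster of $z$, and $\cC_z'\subset\cC_z$ its cluster after the edges of $\bar\gamma$ have been closed. The measure on $G\setminus\bar\gamma$ is the measure on $G$ conditioned on $\bar\gamma$ being closed. Therefore FKG gives
\begin{align}\label{derivative}
-\frac d{d\theta}\log\mathcal R(\theta)&=\delta r^{-\frac{15}8}\sum_z\left(\langle\sigma_z\rangle_{G,b_\theta}-\langle\sigma_z\rangle_{G\setminus\bar\gamma,b_\theta}\right)\notag\\
&\ge\delta r^{-\frac{15}8}\sum_z\phi_{G,b_\theta}\left[\tanh\theta\mass(\cC_z)-\tanh\theta\mass(\cC_z')\right].
\end{align}
All terms in the last sum are non-negative.

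For $1\le i\le t/(50r)-1$ let $x_i$ be the first vertex of $\gamma$ at distance $50ri$ from $x$. The boxes $\Lambda_{20r}(x_i)$ are disjoint and lie in $G$. Fix $i$ and use coordinates centred at $x_i$. After $x_i$ the backbone reaches the boundary of $[-8r,8r]^2$. We assume that it first does so on the right side, since otherwise we can rotate the tube. Then a piece of $\gamma$ crosses $[0,8r]\times[-8r,8r]$ from left to right. Any path in $U$ from $B^-$ to $B^+$ has to cross this piece, so by Claim \ref{barrier} it uses an edge of $\bar\gamma$.

Now let $\cC$ be a cluster counted in $\Upsilon_{K_0}$ and let $z\in\cC\cap B^-$. Then $\cC_z'\subset\cC\setminus B^+$, and so
\begin{align*}
\tanh\theta\mass(\cC_z)-\tanh\theta\mass(\cC_z')\ge\frac{\theta\,\mass(\cC\cap B^+)}{\cosh^2K_0}.
\end{align*}
By Lemma \ref{tube}, each box $\Lambda_{20r}(x_i)$ thus contributes at least $c\theta$ to \eqref{derivative}. Integrating from $\mathcal R(0)=1$ gives $\mathcal R(\frac12)\le Ce^{-ct/r}$ for every $\gamma$, and \eqref{decay} follows from Lemma \ref{backbone}.
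\end{proof}

\section{Proof of Proposition \ref{small}}
We first pass to fermions. Let $(\maj_a)_{a\in\Z}$ be Majorana operators, that is, anticommuting self-adjoint unitaries. The Jordan--Wigner transformation $X_j=i\maj_{2j}\maj_{2j+1}$, $Z_jZ_{j+1}=i\maj_{2j+1}\maj_{2j+2}$ identifies the spin-flip invariant local observables with the even polynomials in the $\maj_a$. Let $\tilde\Omega$ be the state that equals $\Omega$ on even polynomials and vanishes on odd ones. Let $\nu$ be the average of $\tilde\Omega$ and its image under $\maj_a\mapsto\maj_{a+1}$. Then $\nu$ is invariant under this shift.

If $V$ is a space of finitely supported real sequences of even dimension, the operators $\sum_av_a\maj_a$ with $v\in V$ generate a full matrix algebra. Let $S_\nu(V)$ be the entropy of $\nu$ on it. Let $W_n$ consist of the sequences supported in $[-n,n)$. Then
\begin{align}\label{fermions}
|S_\nu(W_n)-S_\Omega(n)|\le C.
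\end{align}
Indeed, on an interval of spins $\tilde\Omega$ is the average of $\Omega$ and its spin flip. The entropy of an average of two states is within $\log2$ of the average entropy. Finally, a window of $2n$ indices and its shift by one both lie in a window of $2n+2$ indices, so their entropies differ by at most $2\log2$.

The covariance $\Gamma_{aa'}=\frac12\nu(\maj_a\maj_{a'})$ satisfies $\Gamma\ge0$ and $\Gamma+\overline\Gamma=1$. Hence $\Gamma_{aa'}=\frac1{2\pi}\int_{-\pi}^\pi\hat\Gamma(k)e^{ik(a-a')}dk$ with $0\le\hat\Gamma\le1$ and $\hat\Gamma(-k)=1-\hat\Gamma(k)$. Let $\Pi$ be the projection with symbol $1_{(0,\pi)}$, which is the covariance of the critical ground state. Write $\Gamma_V$ for the compression of $\Gamma$ to $V\otimes\mathbb C$. The quasi-free state with covariance $\Gamma$ has on $V$ the entropy
\begin{align*}
\mathcal S(\Gamma,V)=-\Tr\Gamma_V\log\Gamma_V=\tfrac12\Tr\eta(\Gamma_V),\qquad\eta(x)=-x\log x-(1-x)\log(1-x).
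\end{align*}
Jin and Korepin \cite{JK04} showed that $\Tr\eta(T_w)=\frac13\log w+O(1)$, where $T_w$ is the $w\times w$ Toeplitz matrix whose symbol is the indicator of a half-circle. That is,
\begin{align}\label{jk}
\left|\mathcal S(\Pi,W_n)-\tfrac16\log n\right|\le C.
\end{align}
We will compare $\Gamma$ with $\Pi$, and then $\nu$ with its quasi-free approximation. Put $\mathcal E=1+n^2\varepsilon+n^2(g-1)^2$.

\begin{lemma}\label{covariance}
For every $V\subset W_{3n}$ of even dimension, $|\mathcal S(\Gamma,V)-\mathcal S(\Pi,V)|\le C\mathcal E$.
\end{lemma}
\begin{proof}
Let $y=|\hat\Gamma-1_{(0,\pi)}|$, which is an even function. We first bound $y$ by the energy. The covariance of $\tilde\Omega$ has period two. For $k\in(0,\pi)$ it acts on the plane waves $e^{ika},e^{i(k-\pi)a}$ by a $2\times2$ matrix $0\le\mathsf G(k)\le1$. The shift by one changes the sign of the off-diagonal entries, so $y(k)=1-\mathsf G_{11}(k)$. In this basis
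\begin{align*}
\Omega(gX_0+Z_0Z_1)=\frac1\pi\int_0^\pi\Tr\mathsf H(k)\mathsf G(k)\,dk,\qquad\mathsf H(k)=\begin{pmatrix}(1+g)\sin k&i(g-1)\cos k\\-i(g-1)\cos k&-(1+g)\sin k\end{pmatrix}.
\end{align*}
The eigenvalues of $\mathsf H(k)$ are $\pm E(k)$ with $E(k)=\sqrt{1+g^2-2g\cos2k}\ge\sin k$. Let $u_\pm$ be unit eigenvectors, with the phase chosen so that $\|u_+-(1,0)\|\le|g-1|/\sin k$. With $y_1(k)=\langle u_+,(1-\mathsf G)u_+\rangle$ we find
\begin{align*}
\pi\varepsilon=\int_0^\pi E(k)\left(y_1(k)+\langle u_-,\mathsf Gu_-\rangle\right)dk\ge\int_0^\pi y_1(k)\sin k\,dk,\qquad y(k)\le2y_1(k)+\frac{2(g-1)^2}{\sin^2k}.
\end{align*}
Let $w=6n$ and $\lambda(k)=(1+w|\sin k|)^{1/2}$. We use $y\le1$ where $w|\sin k|\le1$ and the last display elsewhere, and obtain
\begin{align}\label{weighted}
w\int_{-\pi}^\pi\lambda(k)y(k)\,dk\le C\mathcal E.
\end{align}

Let $f(x)=x-x\log x$ on $[0,1]$ and $f(x)=1$ for $x\ge1$. This function is concave and non-decreasing with $f(0)=0$. So $\Tr f$ is monotone on positive matrices, and it is subadditive by Rotfel'd's inequality \cite[Theorem IV.2.14]{Bha97}. Let $M\ge0$ be the operator with symbol $y$. Then $\Gamma\le\Pi+M$ and $\Pi\le\Gamma+M$. Since $\Tr\Gamma_V=\Tr\Pi_V=\frac12\dim V$,
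\begin{align*}
|\mathcal S(\Gamma,V)-\mathcal S(\Pi,V)|=|\Tr f(\Gamma_V)-\Tr f(\Pi_V)|\le\Tr f(M_V)\le\Tr f(M_{W_{3n}}),
\end{align*}
where the last step is eigenvalue interlacing. Consider the basis $w^{-1/2}e^{ik_pa}$ of $W_{3n}\otimes\mathbb C$, where $k_p=2\pi p/w$ and $0\le p<w$. The diagonal entries $m_p$ of $M$ in this basis are averages of $y$ against the Fej\'er kernel. Measuring $|k-k_p|$ on the circle, we have
\begin{align*}
m_p\le Cw\int_{-\pi}^\pi\frac{y(k)\,dk}{(1+w|k-k_p|)^2},\qquad\lambda(k_p)\le\lambda(k)(1+w|k-k_p|)^{\frac12}.
\end{align*}
Hence $\sum_p\lambda(k_p)m_p\le C\mathcal E$ by \eqref{weighted}. Concavity and the bound $f(x)\le\lambda x+e^{-\lambda}$, valid for all $\lambda\ge0$, now give
\begin{align*}
\Tr f(M_{W_{3n}})\le\sum_pf(m_p)\le\sum_p\left(\lambda(k_p)m_p+e^{-\lambda(k_p)}\right)\le C\mathcal E.
\end{align*}
This proves the lemma.
\end{proof}

The logarithm in \eqref{jk} is caused by the sharp ends of the window. We remove it by smoothing the ends with the folding projections of Coifman and Meyer \cite{CM91}.

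\begin{lemma}\label{smooth}
There is a space $V$ of even dimension with $W_n\subset V\subset W_{3n}$ and $\mathcal S(\Pi,V)\le C$.
\end{lemma}
\begin{proof}
Fix a smooth even function $\chi:\R\to[0,1]$ which is $1$ on $[-1,1]$, vanishes outside $(-3,3)$, and satisfies $\chi(2+t)^2+\chi(2-t)^2=1$ for $|t|\le1$. Let $\chi_n$ be multiplication by $\chi(a/n)$. Define
\begin{align*}
(\mathsf R_\pm v)_a=(-1)^av_{\pm4n-a},\qquad P=\chi_n(1+\mathsf R_+-\mathsf R_-)\chi_n.
\end{align*}
The operator $P$ is the identity on $[-n,n]$ and vanishes outside $(-3n,3n)$. On each pair $\{2n-t,2n+t\}$ or $\{-2n-t,-2n+t\}$ with $0<t<n$ it is a projection of rank one. It equals $1$ at the index $2n$ and $0$ at $-2n$. So $P$ is a real orthogonal projection of rank $4n$, and we let $V$ be its range.

Since $\eta(x)\le2\sqrt{x(1-x)}$ and $P\Pi P-(P\Pi P)^2=P\Pi(1-P)\Pi P$, we have $\mathcal S(\Pi,V)\le\|(1-P)\Pi P\|_1\le\|[P,\Pi]\|_1$. The reflections $\mathsf R_\pm$ map the momentum $k$ to $\pi-k$, so they commute with $\Pi$. Therefore $\|[P,\Pi]\|_1\le6\|[\chi_n,\Pi]\|_1$.

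Let $\zeta$ be the unitary operator of multiplication by $(a-in)/(a+in)$. The commutator $[\zeta,\Pi]$ has the entries
\begin{align*}
\frac{n\left((-1)^{a-a'}-1\right)}{\pi(a+in)(a'+in)}.
\end{align*}
So it has rank at most two and trace norm at most $4$, and $\|[\zeta^l,\Pi]\|_1\le4|l|$ for $l\in\Z$. Now $\chi(x)$ is a smooth function of the point $(x-i)/(x+i)$ on the unit circle. Its Fourier series gives $\chi_n=\sum_l\hat\chi_l\zeta^l$ with rapidly decaying coefficients that do not depend on $n$. Hence $\|[\chi_n,\Pi]\|_1\le C$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{small}]
Let $\nu^G$ be the quasi-free state with covariance $\Gamma$. On the algebra of any $V$ of even dimension, $\nu^G$ is a product over suitable fermionic modes, and these modes have the same mean occupation numbers under $\nu$. Hence the relative entropy of $\nu$ with respect to $\nu^G$ on that algebra equals $\mathcal S(\Gamma,V)-S_\nu(V)$. This quantity is the nonfreeness of \cite{GM07}. It is non-negative, and by monotonicity of relative entropy it increases with $V$. For the space $V$ of Lemma \ref{smooth} we get, using Lemma \ref{covariance},
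\begin{align*}
0\le\mathcal S(\Gamma,W_n)-S_\nu(W_n)\le\mathcal S(\Gamma,V)\le\mathcal S(\Pi,V)+C\mathcal E\le C\mathcal E.
\end{align*}
Together with Lemma \ref{covariance} for $W_n$, \eqref{jk} and \eqref{fermions}, this gives $|S_\Omega(n)-\frac16\log n|\le C\mathcal E$.
\end{proof}

\end{document}
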